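\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\proof}{\noindent{\bf Proof. }}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\J}{{\mathcal J}}
\newcommand{\st}{{\rm st}}
\newcommand{\cehz}{c_{\rm EHZ}}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\CZ}{CZ}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\def\Re{{\rm Re\,}}
\def\Im{{\rm Im\,}}

\begin{document}

\title{The Gromov width of the pentagon product}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Abstract.
We compute the Gromov width of the product of two regular pentagons
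that disproved Viterbo's conjecture. The upper bound is a case of a
general theorem: the width of a Lagrangian product of planar convex
bodies is at most the length of any star polygon divided by its
degree. Balls of the matching size come from filling a torus by
Lagrangian discs.
\bigskip

\section{Introduction}

Haim-Kislev and Ostrover \cite{HO} disproved Viterbo's conjecture
\cite{Vi} by means of a Lagrangian product of two regular pentagons.
This body has too little volume to contain a symplectic ball whose
capacity is the least action of a closed characteristic on its
boundary. Their argument leaves open how large a ball it does contain.
In this paper we answer that question. The answer is half the action
of a closed characteristic which is a trefoil knot. It comes from an
obstruction that is present in all products of planar convex bodies.

We equip $\R^4=\R^2_q\times\R^2_p$ with the forms
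$$
\lambda=\tfrac12(p\cdot dq-q\cdot dp),\qquad \omega=d\lambda .
$$
The ball of radius $r$ has capacity $\pi r^2$. The {\it Gromov width}
$c_G(X)$ of a convex body $X$ is the supremum of the capacities of the
balls that embed symplectically in its interior. It depends
continuously on $X$. Let $\cehz(X)$ be the least action of a closed
(generalized) characteristic on $\partial X$. There are two classical
bounds:
\begin{equation}
\label{classical}
c_G(X)\le\cehz(X),\qquad c_G(X)\le\sqrt{2\vol X}.
\end{equation}

Let $K\subset\R^2_q$ and $T\subset\R^2_p$ be convex bodies, and let
$h_T$ be the support function of $T$. The {\it length} of a closed
polygon $S=(q_1,\dots,q_m)$ is
$\ell_T(S)=\sum h_T(q_{i+1}-q_i)$.

\begin{definition}
\label{star}
A star of degree $d\ge1$ in $K$ is a closed polygon with $2d+1$
vertices $q_i\in\partial K$ that admit outer unit normals $\nu_i$
with the following property. Each $\nu_{i+1}$ is obtained by rotating
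$\nu_i$ through an angle in $(0,\pi)$, always in the same direction,
and these $2d+1$ angles add up to $2\pi d$.
\end{definition}

\noindent
{\bf Example.}
The pentagram through the midpoints of the sides of a regular pentagon
is a star of degree $2$. A star of degree $1$ is a triangle whose
normals positively span the plane. For smooth strictly convex bodies,
the infimum of the lengths of such triangles is $\cehz(K\times T)$
(see \cite{BB,AO,ABKP}).
\bigskip

The obstruction is the following.

\begin{thm}
\label{upper}
Let $K$ and $T$ be planar convex bodies, and let $S$ be a star of
degree $d$ in $K$. Then $c_G(K\times T)\le \ell_T(S)/d$.
\end{thm}

Identify $\R^2$ with $\C$, and let $P_n$ be the convex hull of the
$n$-th roots of unity. The body of \cite{HO} is $P_5\times iP_5$.
For this body Theorem \ref{upper} is sharp.

\begin{thm}
\label{pentagon}
$\displaystyle c_G(P_5\times iP_5)
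=5\cos^2\frac{\pi}{5}\,\sin\frac{2\pi}{5}=3.112\ldots$
\end{thm}

The two bounds in (\ref{classical}) are $3.440\ldots$ and
$3.362\ldots$ here. Thus one ball fills at most the fraction
$(7+3\sqrt5)/16=0.856\ldots$ of the pentagon product, and this
fraction is optimal. Stars also separate $c_G$ from $\cehz$ where
the volume does not.

\begin{cor}
\label{heptagon}
For $X=P_7\times iP_7$ we have $c_G(X)<\cehz(X)<\sqrt{2\vol X}$.
\end{cor}

We call a planar convex body an {\it oval} if its boundary is smooth
and has positive curvature. The balls in Theorem \ref{pentagon} are
produced by the following result.

\begin{thm}
\label{lower}
Let $K$ be an oval and $T$ a planar convex body. Suppose there are a
diffeomorphism $\theta:\partial K\to\R/a\Z$ and a smooth function $f$
on $\partial K$ such that
\begin{equation}
\label{dominate}
h_T(q'-q)\ge\dist(\theta(q),\theta(q'))+f(q')-f(q),
\qquad q,q'\in\partial K .
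\end{equation}
Then $c_G(K\times T)\ge a$.
\end{thm}

Abbondandolo, Edtmair and Kang \cite{AEK} showed that the largest
normalized capacity of a convex body in $\R^4$ is always $\cehz$.
The smallest one, $c_G$, is known for the Lagrangian bidisc
\cite{Ra}, for convex bodies that are toric \cite{GHR}, and for
products of two centrally symmetric bodies \cite{OA,Sy}, among other
cases. In all of these it equals $\cehz$. To our knowledge, Theorem
\ref{pentagon} is the first computation for a convex body on which the
two differ. For the volume inequality on planar products see
\cite{BMP}. We do not decide whether the infimum over all stars in
Theorem \ref{upper} always equals the width.

We prove Theorem \ref{upper} by Gromov's method \cite{Gr}, applied to
a holomorphic plane with a point of multiplicity $d$ at the center of
the ball. Punctured curves and cuspidal curves have served as
embedding obstructions in the work of Hind--Kerman \cite{HK} and
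McDuff--Siegel \cite{MS}. The difficulty is that the plane could
disappear as the almost complex structure varies. We exclude this by
comparing the index of a billiard trajectory with its self-linking
number. The idea that the index bounds the number of bounces is due to
Benci and Giannoni \cite{BG}.

Theorem \ref{lower} is a symplectic counterpart of Ivanov's filling
inequality for the hemisphere \cite{Iv}. From there we borrow the use
of a circle of functions whose differentials trace a simple closed
curve. The disc cotangent bundle of the round open hemisphere is
itself a ball, as Ferreira and Ramos \cite{FR} proved.

\section{Closed characteristics}

Radial projection identifies every star-shaped hypersurface with the
sphere $S^3$ and its contact structure $\ker\lambda$. The standard
complex structure $J_\st$ is given by the coordinates $p+iq\in\C^2$.

Let $x$ be a closed curve with $\lambda(x')>0$ that projects to a
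knot. Its self-linking number $\slk(x)$ is the linking number with the
push-off along a global non-vanishing section of the contact planes.
If $w$ is a vector field along $x$, nowhere parallel to $x'$, with
$\omega(x',w)=0$, then
\begin{equation}
\label{framing}
\lk(x,x+\epsilon w)=\slk(x)+{\rm wind}\,\det\nolimits_\C(x',w).
\end{equation}
Indeed, for the global section the determinant has a logarithm because
$S^3$ is simply connected, and an extra turn of $w$ adds $1$ to both
sides. We apply this also to polygons, letting $x'$ at a corner run
through the segment between its one-sided values.

Let $x$ be a closed characteristic on a smooth convex hypersurface $Y$
of positive curvature. We denote by $A(x)$ its action and by $\rho(x)$
the rotation number, in full turns, of the linearized flow in a global
trivialization of the contact planes. If $x$ is non-degenerate, its
Conley--Zehnder index is
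$\CZ(x)=\lfloor\rho(x)\rfloor+\lceil\rho(x)\rceil$, and $\CZ(x)\ge3$
by \cite{HWZ2}. If $x$ is the $r$-fold cover of a simple
characteristic $y$, then $\rho(x)=r\rho(y)$, and we put
$$
\sigma(x)=r^2\slk(y)+(r-1)\rho(x).
$$

Let $Y$ be a level of a function $H$ with positive definite Hessian,
and let $x$ be an orbit of period $\tau$ of the system $q'=H_p$,
$p'=-H_q$. For $u=(u_q,u_p)\in L^2([0,k\tau],\R^4)$ of mean zero, let
$z$ be a closed curve with $z'=(u_p,-u_q)$. Ekeland's quadratic
form is
$$
Q_k(u)=\int_0^{k\tau}\langle H''(x)^{-1}u,u\rangle\,dt-2\int_z p\cdot dq .
$$
Its negative index $i_k$ satisfies $i_k/k\to2\rho(x)$ (see
\cite{Ek,Lo}). Concatenating test functions gives
$i_{k+l}\ge i_k+i_l$. Hence
\begin{equation}
\label{Ekeland}
i_k\le 2k\rho(x).
\end{equation}

For the rest of this section $K$ and $T$ are ovals with the origin in
their interiors, and $\alpha(q)$, $\beta(p)$ are their gauge functions.
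A {\it billiard trajectory} is a critical point of $\ell_T$ among
closed polygons with $m\ge2$ vertices on $\partial K$, consecutive
ones being distinct. Put $p_i=\nabla h_T(q_{i+1}-q_i)\in\partial T$.
Criticality means that $p_{i-1}-p_i$ is a multiple, necessarily
positive, of the outer normal at $q_i$. The segments
$$
(q_i,p_i)\to(q_{i+1},p_i)\to(q_{i+1},p_{i+1})
$$
form a closed characteristic $\gamma$ on $\partial(K\times T)$ whose
action is the length of the trajectory. It is embedded if the
trajectory is primitive. By strict convexity,
$\nabla\alpha\cdot\nabla\beta\ne0$ at its corners.

\begin{lemma}
\label{knot}
For a primitive billiard trajectory with $m$ vertices,
$\slk(\gamma)\le m^2/4-m$. If the trajectory is a star of degree
$d\ge2$, then $\gamma$ is the positive $(d,d+1)$ torus knot and
$\slk(\gamma)=d^2-d-1$.
\end{lemma}

\proof
Let $\nu(s)=e^{2\pi is}$, and let $\perp$ denote rotation by $\pi/2$.
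We label by $s$ the point of $\partial K$ with outer normal $\nu(s)$,
and by $t$ the point of $\partial T$ with outer normal $\nu(t)^\perp$.
The points $q_i$ and $p_i$ have labels with
$$
s_i<t_i<s_{i+1}<s_i+1,\qquad s_{i+m}=s_i+k,
$$
and $t_i$ is a strictly increasing function of both $s_i$ and
$s_{i+1}$. Let $\tilde\gamma$ be the polygon obtained by adding a
small $\epsilon>0$ to all labels.

We first compute $\lk(\gamma,\tilde\gamma)$. The sphere
$\partial(K\times T)$ is the union of the solid tori
$U_1=K\times\partial T$ and $U_2=\partial K\times T$. Their cores have
linking number $-1$, since the basis
$(\partial_{q_1},\partial_{q_2},\partial_{p_1},\partial_{p_2})$ is
negatively oriented. Each segment of the two polygons lies in a
meridian disc. Push it inside this disc toward the boundary arc along
which the label increases. We get two staircases of class $(k,k)$ near
the torus $\partial K\times\partial T$, with horizontal arcs in $U_1$
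and vertical arcs in $U_2$.

Now move all of $\gamma$ into $U_2$ and all of $\tilde\gamma$ into
$U_1$. The linking number becomes $-k^2$. One crossing change occurs
wherever a horizontal arc of $\gamma$ crosses a vertical arc of
$\tilde\gamma$. Each of them lowers the linking number by $1$, as the
two meridians show: they are unlinked before the move and isotopic to
the cores after it. Every vertical circle meets the horizontal arcs of
$\gamma$ exactly $k$ times, so there are at most $mk$ crossings. Thus
\begin{equation}
\label{linking}
\lk(\gamma,\tilde\gamma)\le mk-k^2\le m^2/4 .
\end{equation}

Next we use (\ref{framing}). Up to homotopy, $\tilde\gamma$ is the
push-off along the following field $w$. On a segment of direction
$(v,0)$ we have $w=(0,v^\perp)$, and the determinant is a positive
multiple of $i$. On a segment of direction $(0,-\nu)$ we have
$w=(\nu^\perp,0)$, and it is a positive multiple of $-i$. At a corner
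both vectors are interpolated linearly, and the real part of the
determinant has the sign of $-\nu\cdot v$. This sign is negative on
arrival at $\partial K$ and positive on departure. So each of the $2m$
corners adds $\pi$ to the argument, and
$\slk(\gamma)=\lk(\gamma,\tilde\gamma)-m$. The first assertion follows.

Let the trajectory be a star. After a reflection we may assume that
its normals turn counterclockwise. Then $m=2d+1$, $k=d$, and
$s_{i-2}+1>s_i$ for all $i$. The vectors $(-2,1)$ and $(m,-d)$
generate $\Z^2$, so the sign of $s_{i+j}+l-s_i$ is independent of $i$
for all integers $j,l$. Consequently $s_i\le s_j+l<s_{i+1}$ implies
$t_{j-1}+l<t_i\le t_j+l$. Hence all $mk$ crossings are present, and
$\slk(\gamma)=d(d+1)-m=d^2-d-1$.

Moreover, both $(s_i)$ and $(t_i)$ have the same cyclic order modulo
$1$ as $(id/m)$. If we number them in this order, the corners of
$\gamma$ are at the positions $(l,l)$ and $(l+d,l)$, $l\in\Z/m\Z$.
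This is the standard grid diagram of the $(d,d+1)$ torus knot or of
its mirror image (see \cite{OSS}). Transverse negative torus knots
have negative self-linking number \cite{EH}, so the knot is positive.
Q.E.D.
\medskip

We now round the corners of $K\times T$. For large $N$ put
$H^0_N=(\alpha^N+\beta^N)/N$. Choose a smooth function $H_N$ with
positive definite Hessian such that all closed characteristics of
$Y_N=\{H_N=1/N\}$ are non-degenerate. We take it so close to $H_N^0$
that $H_N-H_N^0\to0$ in $C^2$ near $K\times T$, and that the
characteristic directions of $Y_N$ and of $\{H^0_N=1/N\}$, projected
to $S^3$, differ by $o(1)$ in $C^2$. The bodies $X_N$ bounded by $Y_N$
converge to $K\times T$.

\begin{lemma}
\label{tube}
Let $\gamma$ come from a primitive billiard trajectory.
\begin{itemize}
\item[(i)]
If closed characteristics $x_N$ of $Y_N$ converge uniformly to the
$r$-fold cover of $\gamma$, then
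$\sigma(x_N)=r^2\slk(\gamma)+(r-1)\rho(x_N)+o(1)$.
\item[(ii)]
If the trajectory is a non-degenerate critical point of $\ell_T$, then
for large $N$ there is a simple closed characteristic $y_N$ on $Y_N$
with the knot type and self-linking number of $\gamma$, and
$A(y_N)\to A(\gamma)$.
\end{itemize}
\end{lemma}

\proof
We work on $S^3$. Up to an error that tends to $0$ in $C^2$, the
characteristics of $Y_N$ are directed by the projection of
$$
\mu\,(\beta\nabla\beta,0)+(1-\mu)(0,-\alpha\nabla\alpha),\qquad
\mu=\frac{1}{1+(\alpha/\beta)^{N-2}} .
$$
Near an interior point of a segment of $\gamma$, these fields converge
in $C^2$. Near a corner, the derivative of $\log(\alpha/\beta)$ along
each of the two summands has the sign of
$\nabla\alpha\cdot\nabla\beta\ne0$.

Choose smooth coordinates $(t,z)\in\R/\Z\times\C$ near $\gamma$ such
that $t$ increases along $\gamma$, is a function of $\alpha/\beta$
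near each corner, and the constant framing in $z$ is the one that
defines $\slk$. The characteristics become the solutions of an
equation $dz/dt=Z_N(t,z)$. Near the corners $\mu$ depends on $t$ only.
Therefore $Z_N$ and its first two derivatives in $z$ are bounded
uniformly in $N$, and they converge for all but finitely many $t$.
In particular, the return maps converge in $C^1$ to the return map of
the billiard. A non-degenerate critical point of $\ell_T$ is a
non-degenerate fixed point of the latter. This proves (ii).

For (i), suppose first that $x_N$ is simple. It is then a closed braid
given by a solution $z(t)$ of period $r$, and
$$
\slk(x_N)=r^2\slk(\gamma)+\sum_{j=1}^{r-1}W_j ,
$$
where $W_j$ is the winding number of $z(t+j)-z(t)$ over $[0,r]$. This
difference solves a periodic linear equation whose coefficients differ
by $o(1)$ from those of the linearized equation along $x_N$. By
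continuity of the rotation number, $W_j=\rho(x_N)+o(1)$. This gives
(i) for simple $x_N$. The general case follows by applying the formula
to the underlying simple characteristic and substituting in the
definition of $\sigma$.
Q.E.D.

\begin{prop}
\label{key}
Let $L>0$ and let $d\ge2$ be an integer. For large $N$, every closed
characteristic $x$ on $Y_N$ with $A(x)\le L$ and $\rho(x)\le d$
satisfies
$$
1+\sigma(x)<d(d-1).
$$
\end{prop}

\proof
Suppose that $x_N=(q_N,p_N)$ is a sequence of counterexamples,
parametrized as orbits of $H_N$. Up to errors tending to $0$,
$$
q_N'=\beta^{N-1}\nabla\beta,\qquad p_N'=-\alpha^{N-1}\nabla\alpha,
\qquad\lambda(x_N')=1/2 .
$$
The periods are bounded. They are also bounded away from $0$, because
$\cehz(X_N)$ is. A subsequence converges uniformly to a Lipschitz loop
$(q,p)$ of period $\tau>0$, with weak$^*$ convergence of the
derivatives. The limit satisfies
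$$
q'=\mu\nabla\beta(p),\qquad p'=-(1-\mu)\nabla\alpha(q),
$$
where $0\le\mu\le1$. Here $\mu=1$ where $q\notin\partial K$, and
$\mu=0$ where $p\notin\partial T$.

Call a time interval {\it active} if $p$ is non-constant on some
initial part of it and $q$ is non-constant on the remaining part. On
an active interval the kernel $p'(s)\cdot q'(t)$, $s<t$, is not zero
almost everywhere. Otherwise, after almost every time $s$ with
$p'(s)\ne0$, the point $q(t)$ would stay on the tangent line to $K$ at
$q(s)$. By strict convexity it would be constant.

Let $I_1<\dots<I_n$ be active intervals with disjoint interiors in
$(0,k\tau)$. Put
$$
B(a,b)=\iint_{s<t}b(s)a(t)\,p'(s)\cdot q'(t)\,ds\,dt ,
$$
and choose bounded functions $a_j,b_j$ supported in $I_j$ with
$B(a_j,b_j)\ne0$. The matrix $B(a_i,b_j)$ is triangular and
invertible. Hence $-2B(a,b)$ is a quadratic form of negative index $n$
on the pairs $a\in{\rm span}(a_j)$, $b\in{\rm span}(b_j)$.
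To such a pair we assign
$$
u=\frac{1}{N-1}H_N''(x_N)(bq_N,ap_N).
$$
Euler's identity for $\alpha^N$ and $\beta^N$ gives
$$
(u_p,-u_q)=(aq_N',bp_N')+o(1),\qquad
\langle H_N''(x_N)^{-1}u,u\rangle=o(1).
$$
The requirement that $u$ have mean zero imposes four linear
conditions, and under them $Q_k(u)=-2B(a,b)+o(1)$, uniformly for
bounded $(a,b)$. By (\ref{Ekeland}),
\begin{equation}
\label{active}
n-4\le 2kd .
\end{equation}

In particular, the number of disjoint active intervals is bounded.
Hence the period splits into finitely many intervals on which
alternately $\mu=1$ and $\mu=0$. The limit loop is therefore the
$r$-fold cover of a polygon $\gamma$ that comes from a primitive
billiard trajectory with $m\ge2$ vertices. We can take $n=krm-1$ in
(\ref{active}). Letting $k\to\infty$, we see that $M=rm/2$ satisfies
$r\le M\le d$. By Lemma \ref{knot},
$$
r^2\slk(\gamma)\le M^2-2rM\le d^2-2rd .
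$$
Now Lemma \ref{tube}(i) gives
$$
1+\sigma(x_N)\le 1+d^2-2rd+(r-1)d+o(1)=d(d-1)+1-rd+o(1).
$$
Since $rd\ge2$, this is a contradiction.
Q.E.D.

\section{Deformation of planes}

In this section $X$ is a convex body with the origin in its interior.
Its boundary $Y$ is smooth and has positive curvature, and all closed
characteristics of $Y$ are non-degenerate.

\begin{prop}
\label{deform}
Let $D\ge2$. Let $y$ be a simple closed characteristic of $Y$ that is
a positive $(D,D+1)$ torus knot with $\slk(y)=D^2-D-1$. Suppose that
for every $d=2,\dots,D$, all closed characteristics with $A(x)\le A(y)$
and $\rho(x)\le d$ satisfy $1+\sigma(x)<d(d-1)$. Then
$c_G(X)\le A(y)/D$.
\end{prop}

We regard $\R^4\setminus\{0\}$ as the symplectization of $Y$ and fix a
compatible cylindrical almost complex structure $J_Y$ on it. Let $\J$
be the set of $\omega$-tame structures on $\R^4$ that equal $J_\st$
near $0$ and $J_Y$ near infinity. Any two of them are joined by a path
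in $\J$. Paths and perturbations are always constant on fixed
neighborhoods of $0$ and of infinity.

By a {\it plane} we mean a simple (not multiply covered) finite energy
$J$-holomorphic map $u:\C\to\R^4$, where $J\in\J$. It is asymptotic to
a closed characteristic $x$. We put $A(u)=A(x)$ and denote by $d(u)$
the multiplicity of its image at $0$. The plane lifts to the blow-up
of $\R^4$ at $0$, where it has intersection number $d(u)$ with the
exceptional curve. The Fredholm index of the lift is
$$
\ind(u)=\CZ(x)-1-2d(u).
$$
Let $Z(u)$ be the number of critical points of the lift, counted with
multiplicity. We call $u$ {\it regular} if its lift is Fredholm
regular. A regular plane persists, with the same $x$ and $d(u)$, under
small changes of $J$. We use the following known facts for planes
through the origin.

\begin{itemize}
\item[(a)] (Adjunction.)
The number $\delta(u)$ of singularities, counted as double points,
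satisfies $2\delta(u)\le1+\sigma(x)$. This is the relative adjunction
formula together with the writhe bound (see \cite{Hu}). Since $u$ is a
complex curve near $0$, we also have $2\delta(u)\ge d(u)(d(u)-1)$.

\item[(b)] (Automatic transversality, \cite[Theorem 1]{We}.)
If $\ind(u)\ge2Z(u)$, then $u$ is regular.

\item[(c)] (Genericity.)
Each critical point is a condition of codimension $2$. Thus
$\ind(u)\ge2Z(u)$ for generic $J$, and $\ind(u)+1\ge2Z(u)$ at the
interior points of a generic path (see \cite[\S3]{We}).

\item[(d)] (Removal of branch points, \cite{Mc}.)
A plane can be made immersed near a critical point by a small local
change of $u$ and $J$.
\end{itemize}

\begin{lemma}
\label{even}
Let $J$ be generic and let $\CZ(x)$ be even. For $d\ge1$, the space
$\mathcal M$ of planes asymptotic to $x$ with $d(u)=d$ is empty or
non-compact.
\end{lemma}

\proof
By (b) and (c), $\mathcal M$ is a manifold. We pass to its finite
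cover given by asymptotic markers. Write $\CZ(x)=2j$. By \cite{HWZ1},
the eigenvalue of the asymptotic operator that gives the slowest decay
is simple, and its eigenfunction has winding number $j$. The
eigenfunctions that give faster decay have winding numbers at most
$j-1$. The coefficient of the slowest mode in the asymptotic expansion
of $u$ is a smooth function $\kappa:\mathcal M\to\R$. Its differential
is the corresponding coefficient of the normal part of a tangent
vector (see \cite[\S3]{HT}).

The normal parts of tangent vectors fill the kernel of the normal
Cauchy--Riemann operator of the lift \cite[\S3]{We}. The index of this
operator is $\ind(u)-2Z(u)$. It is odd and non-negative, say $2e+1$.
Non-zero elements of the kernel have only positive zeros, and by the
index formula at most $e$ of them. Those with vanishing coefficient
have at most $e-1$ zeros. Hence they cannot vanish at $e$ given
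points, and they form a space of dimension at most $2e$. The kernel
has dimension at least $2e+1$, so $d\kappa\ne0$ everywhere. This is
impossible on a non-empty compact manifold.
Q.E.D.
\medskip

\noindent
{\bf Proof of Proposition \ref{deform}.}
Put $c=A(y)/D$. Call a plane {\it admissible} if $A(u)\le A(y)$ and
$A(u)\le c\,d(u)$.

We first construct one. The link of the cusp
$\zeta\mapsto(\zeta^D,\zeta^{D+1})$ has the knot type and self-linking
number of $y$. By \cite{EH} the two knots are transversely isotopic.
The trace of a transverse isotopy in the symplectization is symplectic
if the isotopy is slow enough, and a symplectic trace remains so when
the isotopy is slowed down further. So we can continue the cusp
outward to the cone over $y$ by an embedded symplectic cylinder. After
a homothety, the resulting surface coincides with this cone outside a
compact subset of the interior of $X$. It is holomorphic for some
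$J\in\J$. This gives an admissible plane with $A(u)=A(y)$ and
$d(u)=D$.

There are finitely many actions below $A(y)$. Among the admissible
planes for all $J\in\J$, choose one of least action. Let $x$ be its
asymptotic characteristic and put $d=\lceil A(x)/c\rceil$. Then
$1\le d\le D$, and the plane has multiplicity at least $d$. We claim
that
\begin{equation}
\label{index}
\CZ(x)\ge2d+1 .
\end{equation}
For $d=1$ this holds by convexity. If it failed for $d\ge2$, we would
have $\rho(x)\le d$, and the hypothesis would contradict (a).

Next we modify the plane. Near a zero of order $k$ write it as
$\zeta^ku_1(\zeta)$ with $u_1(0)\ne0$, and replace $\zeta^k$ by a
nearby polynomial with simple roots. Select $d$ of the zeros so
obtained, and add small generic polynomial maps that vanish at the
selected zeros. Cut off these perturbations on annuli where the plane
is embedded, and adjust $J$ there. Remove the other critical points
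by (d). We obtain $J_0\in\J$ and an immersed $J_0$-holomorphic plane
$u_0$ asymptotic to $x$ with $d(u_0)=d$. By (\ref{index}) and (b), it
is regular.

Let $\mathcal M(J)$ be the space of $J$-holomorphic planes asymptotic
to $x$ with $d(u)\ge d$. We claim that the union of these spaces along
a compact path in $\J$ is compact. By \cite{BEHWZ}, every sequence has
a subsequence converging to a holomorphic building. This building has
genus zero and one positive end, and $\omega$ is exact. Hence its
bottom level consists of covers of planes $v_1,\dots,v_e$, of degrees
$k_1,\dots,k_e$. The action does not increase downward, and the
multiplicity at $0$ does not drop in the limit. Thus
$$
\sum k_iA(v_i)\le A(x)\le c\,d\le c\sum k_i\,d(v_i).
$$
It follows that some $v_i$ is admissible. By minimality of $A(x)$ we
have $e=1$, $k_1=1$, and there are no upper levels. This proves the
claim.

Choose a generic $J$ near $J_0$. Then $\mathcal M(J)\ne\emptyset$
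since $u_0$ is regular. The multiplicity is bounded on $\mathcal M(J)$
by (c), and the planes of maximal multiplicity form a compact set.
By Lemma \ref{even}, $\CZ(x)$ is odd.

Now let $\phi$ be a symplectic embedding of a closed ball $B$ of
capacity $a$ in the interior of $X$. Composing it with a Hamiltonian
diffeomorphism supported in the interior of $X$, we may assume that
$\phi$ is the identity near $0$. Choose $J_1\in\J$ equal to
$\phi_*J_\st$ on $\phi(B)$ and to $J_Y$ outside $X$. Join $J_0$ to
$J_1$ by a generic path $J_t$. Planes asymptotic to $x$ have even
index, so for $0<t<1$ they satisfy $\ind(u)\ge2Z(u)$ by (c). They are
regular by (b). The set of $t$ with $\mathcal M(J_t)\ne\emptyset$ is
therefore open in $[0,1)$. It is closed in $[0,1]$ and contains $0$.
Hence there is a plane $u\in\mathcal M(J_1)$.

By Stokes' formula, the part of $u$ in $X$ has symplectic area at most
$A(x)$. Its preimage under $\phi$ is a complex curve in $B$ of
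multiplicity at least $d$ at the center. By Lelong's inequality this
curve has area at least $da$. Thus $a\le A(x)/d\le c$.
Q.E.D.

\section{Proof of the upper bound}

We first treat stars that are billiard trajectories.

\begin{cor}
\label{orbit}
Let $K$ and $T$ be ovals, and let a star $S$ of degree $d$ be a
billiard trajectory. Then $c_G(K\times T)\le\ell_T(S)/d$.
\end{cor}

\proof
For $d=1$ this is (\ref{classical}). Let $d\ge2$. The vertices of $S$
are distinct. By a small change of $K$ we can vary its curvatures at
these points independently, keeping the points and the tangent lines.
This varies the diagonal entries of the Hessian of $\ell_T$, so we may
assume that $S$ is non-degenerate. By Lemmas \ref{knot} and
\ref{tube}(ii) and Proposition \ref{key}, the body $X_N$ and the
characteristic $y_N$ satisfy the hypotheses of Proposition
\ref{deform} with $D=d$ for large $N$. It remains to let $N\to\infty$.
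Q.E.D.
\medskip

\noindent
{\bf Proof of Theorem \ref{upper}.}
Approximate $K$ and $T$ by ovals. The points of the oval nearest to
the points $q_i+\nu_i$ form a star close to $S$. So we may assume that
$K$ and $T$ are ovals. After a reflection, the normals of $S$ turn
counterclockwise.

Let $q(\theta)$ be the point of $\partial K$ with outer normal
$e^{i\theta}$. Let $w$ be the least length of the polygons
$(q(\theta),q(\theta+\pi))$. It is the minimum of $h_T(z)+h_T(-z)$ on
$\partial(K-K)$. The Lagrange condition says that a minimizer is a
billiard trajectory. Hence $c_G(K\times T)\le w$ by (\ref{classical}).

Let $\Sigma_d$ be the set of closed polygons $q_i=q(\theta_i)$ with
$$
\theta_{i+2d+1}=\theta_i+2\pi d,\qquad
\delta_i:=\pi-(\theta_{i+1}-\theta_i)\ge0 .
$$
The sum of the $\delta_i$ over a period is $\pi$, so $\Sigma_d$ is
compact. Let $s_d$ be the minimum of $\ell_T$ on $\Sigma_d$, and put
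$s_0=0$. We prove by induction that $s_d\ge d\,c_G(K\times T)$.

If all $\delta_i$ are positive at a minimizer, it is a star and a
billiard trajectory, and Corollary \ref{orbit} applies. Otherwise we
may assume $\delta_0=0$. Since $\delta_{-1}+\delta_1\le\pi$, the
points $q_0,q_1,q_{-1},q_2$ lie on $\partial K$ in this cyclic order,
possibly with coincidences. So the segments $[q_{-1},q_0]$ and
$[q_1,q_2]$ meet. The triangle inequality at a common point gives
$$
h_T(q_0-q_{-1})+h_T(q_2-q_1)\ge h_T(q_2-q_{-1})+h_T(q_0-q_1).
$$
Deleting $q_0$ and $q_1$ leaves a polygon of $\Sigma_{d-1}$, in which
the new side has $\delta=\delta_{-1}+\delta_1$; for $d=1$ it leaves a
point. Hence $s_d\ge s_{d-1}+w$, which completes the induction.
Q.E.D.

\section{Filling by Lagrangian discs}

We turn to Theorem \ref{lower}. After rescaling and translating $T$,
which changes $f$ by a factor and a linear function, we may assume
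$a=2\pi$ and $0\in T$. Let $g$ be the convolution of the function
$\dist(0,\cdot)$ on $\R/2\pi\Z$ with a Poisson kernel. Then
$|g'|\le1$, and $g''$ has exactly two zeros. By (\ref{dominate}), the
functions
$$
b_s=g(\theta-s)+f,\qquad s\in\R/2\pi\Z,
$$
satisfy $b_s(q')-b_s(q)\le h_T(q'-q)$ on $\partial K$. Fix an oval
$T_1$ that contains $T$ in its interior.

Let $\Phi$ be a smooth function on $\R^2$ with positive definite
Hessian. Since $K$ is an oval, the problem
\begin{equation}
\label{Dirichlet}
{\rm div}\,\nabla\Phi(\nabla F_s)=0,\qquad F_s|_{\partial K}=b_s
\end{equation}
has a unique solution in $C^\infty(K)$ (see \cite[Chapter 11]{GT}). By
the implicit function theorem it depends smoothly on the data.

\begin{lemma}
\label{gradient}
For a suitable $\Phi$ we have $\nabla F_s(K)\subset T_1$ for all $s$.
\end{lemma}

\proof
Let $h$ be the support function and $\beta$ the gauge function of
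$T_1$. For large $m$ choose $\Phi$ equal to $\beta^m/m$ on
$\{\beta\ge1/2\}$. For example, take a regularized maximum of
$\beta^m/m$ and a small multiple of $1+|p|^2$. The estimates below are
uniform in $s$ and in $q_0\in\partial K$.

Consider the line of covectors whose restriction to the tangent line
at $q_0$ is $db_s$. It meets $T$, so it crosses $\partial T_1$
transversely at two points. Let $p_0$ be the one at which
$e=\nabla\beta(p_0)$ points into $K$ at $q_0$. Then $h(e)=1$ and
$\nabla h(e)=p_0$. Put $z=q_0-\eta e\notin K$. For small $\eta>0$
there is $c>0$ such that
\begin{equation}
\label{cone}
h(q-z)-\eta\ge b_s(q)-b_s(q_0)+c|q-q_0|^2,\qquad q\in\partial K .
\end{equation}
To see this, write $v=q-q_0$. For $|v|\ge C\eta$, where $C$ is a large
constant, (\ref{cone}) holds because $h(v)-h_T(v)\ge c_1|v|$. For
$|v|\le C\eta$, the vector $v$ is uniformly transverse to $e$. So the
left side is at least $p_0\cdot v+c_2|v|^2/\eta$, whereas
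$b_s(q)-b_s(q_0)=p_0\cdot v+O(|v|^2)$.

Fix $\eta$ and put
$$
W(q)=b_s(q_0)+\psi(h(q-z)),\qquad
\psi(\eta)=0,\quad\psi'(r)=(\eta/r)^{1/(m-1)} .
$$
For large $m$ we have $\nabla\Phi(\nabla W)=\eta(q-z)/h(q-z)^2$ on
$K$, and this field has zero divergence. Since $\psi''=O(1/m)$ on the
relevant range, (\ref{cone}) gives $W\ge b_s$ on $\partial K$. Hence
$F_s\le W$, with equality at $q_0$, where $\nabla W=p_0$. The same
argument for $-F_s$ and $-T_1$ gives a lower barrier, whose gradient
at $q_0$ is the other crossing point. So $\nabla F_s(q_0)$ lies
between these two points, and hence in $T_1$. The directional
derivatives of $F_s$ solve the linearized equation. By the maximum
principle, $\nabla F_s\in T_1$ on all of $K$.
Q.E.D.
\medskip

We recall a classical fact of Rad\'o--Kneser type (see \cite{Al}). Let
a smooth function on a closed disc solve an elliptic equation
${\rm div}(M\nabla F)=0$ with smooth symmetric $M$. If its boundary
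values have exactly two critical points, then it has no critical
points. At the boundary this follows from the Hopf lemma.

The fact applies to $F_s-F_{s'}$, $s\ne s'$, and to $\partial_sF_s$,
because $g'$ is strictly monotone between its two extrema. Therefore
$s\mapsto\nabla F_s(q)$ is an embedded loop for every $q\in K$. We
call a smooth family of functions with this property a {\it filling}.
The graphs of the $dF_s$ are disjoint Lagrangian discs, and they sweep
out a hypersurface $\Gamma$ bounded by a torus. Let $\Omega(F)$ be the
set of all $(q,p)$ such that $q$ is interior to $K$ and $p$ is inside
the loop. By Lemma \ref{gradient}, $\Omega(F)\subset K\times T_1$.

Let $\D$ be the unit disc, and let $E^g_s$ be the harmonic function on
it with boundary values $E^g_s(e^{i\varphi})=g(\varphi-s)$. This
family is also a filling.

\begin{lemma}
\label{HJ}
The domains $\Omega(F)$ and $\Omega(E^g)$ are symplectomorphic.
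\end{lemma}

\proof
Let $F^\tau$, $0\le\tau\le1$, be a smooth path of fillings whose
boundary values do not depend on $\tau$. Let $\varrho(q)$ be a
defining function of $K$. Then $\partial_\tau F^\tau_s/\varrho$ is a
smooth function on the embedded hypersurface $\Gamma^\tau$. Extend it
to $\R^4$ with compact support, smoothly in $\tau$, and multiply by
$-\varrho$. We get a Hamiltonian $G_\tau$ such that
$$
\partial_\tau F^\tau_s+G_\tau(q,\nabla F^\tau_s)=0 .
$$
It vanishes on $\partial K\times\R^2$, so its flow preserves
$K\times\R^2$. By the Hamilton--Jacobi equation, the flow carries the
graph of $dF^0_s$ to that of $dF^\tau_s$. Hence it carries
$\Omega(F^0)$ to $\Omega(F^\tau)$.

We apply this twice. Extend $f$ smoothly to $K$. Solve
(\ref{Dirichlet}) with $(1-\tau)\Phi+\tau|p|^2/2$ in place of $\Phi$
and $(1-\tau)f$ in place of $f$, and subtract $(1-\tau)f$ from the
solution. The subtraction changes $\Omega$ by a symplectic translation
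in the fibers. This path ends at the harmonic extensions of
$g(\theta-s)$. Next identify $K$ with $\overline\D$ by a
diffeomorphism that extends $e^{i\theta}$, and use its cotangent lift.
Join the resulting metric on $\overline\D$ linearly to the Euclidean
one, and take harmonic extensions for these metrics. Both paths
consist of fillings, by the fact recalled above.
Q.E.D.
\medskip

\noindent
{\bf Proof of Theorem \ref{lower}.}
Write $z=q_1+iq_2$ and $w=p_1-ip_2$, so that $p\cdot dq=\Re(w\,dz)$.
As the Poisson kernel tends to the delta function, $E^g_s$ converges
uniformly to
$$
\frac{\pi}{2}-\frac4\pi\,\Re\sum_{k\ {\rm odd}}\frac{(ze^{-is})^k}{k^2}.
$$
The corresponding loops are
$w=-\frac{4}{\pi z}\,{\rm artanh}(ze^{-is})$. Put $\xi=zw$ and
$j=\Im\xi$. These loops enclose the domain $\Omega$ given by
$$
|j|<1,\qquad t(\xi):=|\tanh(\pi\xi/4)|<|z|<1
$$
for $z\ne0$, and by $|w|<4/\pi$ for $z=0$. By stability of winding
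numbers, every compact subset of $\Omega$ lies in $\Omega(E^g)$ for a
suitable $g$. Since $T_1$ can be taken arbitrarily close to $T$, it
suffices to embed in $\Omega$ the closed ball of capacity $2\pi R$ for
every $R<1$.

The circle action $(z,w)\mapsto(e^{i\varphi}z,e^{-i\varphi}w)$ has
moment map $j$, up to sign. The quotient of $\R^4$ by this action has
the coordinates $j$ and
$$
\eta=\tfrac12(|z|^2-|w|^2)+i\,\Re\xi\in\C .
$$
On each level of $j$, the reduced area element is
$$
|d\,\Re\xi\wedge d\log|z||=\frac{dA(\eta)}{2\sqrt{j^2+|\eta|^2}},
$$
where $dA$ is the Euclidean one. The ball is $j^2+|\eta|^2\le R^2$.
Its slices are round discs of area $\pi(R-|j|)$. The slice $U_j$ of
$\Omega$ is
$$
t(\xi)^2-|\xi|^2/t(\xi)^2<2\,\Re\eta<1-|\xi|^2 .
$$
It lies between two smooth graphs over the imaginary axis. It contains
$\eta=0$, because $\tan(\pi|j|/4)\le|j|$. Its area is
$$
-\int_\R\log t(x+ij)\,dx=\pi(1-|j|).
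$$
Indeed, the left side is affine on $0\le j\le1$ since $\log t$ is
harmonic, and it equals $\pi$ at $j=0$ and $0$ at $j=1$.

Choose a smooth family of orientation preserving diffeomorphisms
$\psi_j:\C\to U_j$ with $\psi_j(0)=0$. Choose a disc $\Delta$ centered
at $0$ so large that $\psi_j(\Delta)$ has area greater than
$\pi(R-|j|)$ for all $|j|\le R$. Deform $\psi_j$ to its linear part
through the maps $\psi_j(\tau\zeta)/\tau$, and then to the identity.
At each stage, dilate the image of $\Delta$ so that its area stays
constant. The dilation factor is unique, since the area grows strictly
with it. It is also smooth in $j$, since the area of a domain
containing $0$ is a smooth boundary integral minus $\pi|j|$.

A deformation of a closed curve that preserves the enclosed area is
induced by a Hamiltonian supported near the curve. We obtain
Hamiltonians that are smooth in $(j,\eta)$ and vanish near $\eta=0$.
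Extend them in $j$ with compact support and lift them to $\R^4$. Their
flow preserves $j$ and induces the given deformations of the slices.
It carries $\psi_j(\Delta)$ to a round disc containing the slice of
the ball. So its inverse carries the ball into $\Omega$.
Q.E.D.

\section{Regular polygons}

Let $n=2d+1$ and $r=\cos(\pi/n)$. Joining every $d$-th midpoint of the
sides of $P_n$ gives a star of degree $d$. Its sides have Euclidean
length $2r\sin(\pi d/n)$ and are parallel to sides of $P_n$. For one
of its two orientations they are outer normals to the sides of $iP_n$,
whose inradius is $r$. By Theorem \ref{upper},
\begin{equation}
\label{regular}
c_G(P_n\times iP_n)\le\frac{2n}{d}\cos^2\frac\pi n\,\sin\frac{\pi d}{n}.
\end{equation}

\noindent
{\bf Proof of Theorem \ref{pentagon}.}
The upper bound is (\ref{regular}). For the lower bound put $T=iP_5$,
$\kappa=\sin(2\pi/5)$ and $c=\cos(2\pi/5)=0.309\ldots$. Parametrize
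$\partial P_5$ by the piecewise affine map $q(t)$ with
$q(k)=e^{2\pi ik/5}$ for $k\in\Z$. Let $u$ be the odd continuous
function with $u'(t)=1$ where $\dist(t,\Z)<1/4$, and $u'(t)=c$
elsewhere. Put $v(t)=u(t-5/2)$. We claim that for $0\le t'-t\le5/2$,
\begin{equation}
\label{uv}
\begin{aligned}
h_T(q(t')-q(t))&\ge\kappa\,(u(t')-u(t)),\\
h_T(q(t)-q(t'))&\ge\kappa\,(v(t')-v(t)).
\end{aligned}
\end{equation}

Since $i\in T$, we have $h_T\ge\Im$. Consider the odd functions
$$
f_1(x)=\kappa^{-1}\Im q(x)-u(x),\qquad
f_2(x)=-\kappa^{-1}\Im q(x+5/2)-u(x).
$$
By rotational symmetry we may assume $|t+t'|\le1$ in the first
inequality, and we put $x=t'$, $y=-t$. In the second we may assume
$|t+t'-5|\le1$, and we put $x=t'-5/2$, $y=5/2-t$. So it suffices to
show, for $l=1,2$, that
$$
f_l(x)+f_l(y)\ge0\quad\mbox{if}\quad|x-y|\le1,\quad0\le x+y\le5/2 .
$$
Both functions are affine between consecutive points of
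$\frac14\Z$, so it is enough to take $x,y\in\frac14\Z$. Their values
are as follows.
$$
\begin{array}{c|cccccccc}
4x&0&1&2&3&4&5&6&7\\ \hline
4f_1/(1-c)&0&0&1&2&2&0&-1&-2\\
4f_2&0&4c-1&7c-1&4c&2c&0&1-3c&-4c
\end{array}
$$
Let $x\ge y$. A negative term occurs only if $y<0$ or $x\ge3/2$. If
$y<0$, then $|y|\le x\le3/4$, and both functions are non-decreasing on
$[0,3/4]$. If $x=3/2$, then $1/2\le y\le1$. If $x=7/4$, then $y=3/4$.
In each case the sum is non-negative. This proves (\ref{uv}).

Put $\theta=\kappa(u+v)/2$ and $f=\kappa(u-v)/2$. Since $u'+v'=1+c$,
the function $\theta$ is affine in $t$. Over one period it increases by
$$
a=\tfrac52\kappa(1+c)=5\cos^2\frac\pi5\,\sin\frac{2\pi}5 .
$$
The function $f$ is periodic, and (\ref{uv}) is exactly
(\ref{dominate}).

It remains to smooth the data. Mollify $q$, $u$ and $v$ in $t$ with a
narrow kernel. For $t'-t\le1/4$ the inequalities (\ref{uv}) persist,
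because $f_1$ and $f_2$ are non-decreasing on $[-3/4,3/4]$. For
$t'-t\ge1/4$ they persist up to a small error, while their left sides
are bounded away from $0$. The new curve is smooth, regular and
convex, and a $C^1$-small perturbation makes its curvature positive.
Thus, for every $\epsilon>0$, there are ovals arbitrarily close to
$P_5$ that satisfy (\ref{dominate}) with $(1+\epsilon)T$ in place of
$T$. By Theorem \ref{lower} and continuity, $c_G(P_5\times iP_5)\ge a$.
Q.E.D.
\bigskip

\noindent
{\bf Proof of Corollary \ref{heptagon}.}
By (\ref{regular}), $c_G(X)\le3.693\ldots$, while
$\sqrt{2\vol X}=3.869\ldots$. Let $r=\cos(\pi/7)$, and let
$b=2\cos(\pi/14)$ be the length of a long diagonal of $P_7$. We show
that $\cehz(X)=b(1+r)=3.706\ldots$.

By \cite[\S3]{BMP}, $\cehz(X)\ge L$ if and only if $P_7$ contains a
translate of every triangle of length $L$ whose directed sides are
outer normals to sides of $iP_7$. The length of such a triangle is $r$
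times its perimeter. Its angles are either $(\pi/7,\pi/7,5\pi/7)$ or
$(3\pi/7,3\pi/7,\pi/7)$. Take $L=b(1+r)$.

A triangle of the first kind has base $b$, parallel to a long
diagonal. Place the base on that diagonal. The apex is then within
distance $\sin(\pi/14)+\cos(\pi/14)\tan(\pi/7)<0.7<r$ of the center, so
the triangle lies in $P_7$. No larger copy does, since $b$ is the
diameter of $P_7$. A triangle of the second kind has circumradius less
than $0.87<r$, so it fits in the inscribed disc.
Q.E.D.

\end{document}
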